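\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cdim}{Cdim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bi}{{\mathbf{i}}}
\newcommand{\bj}{{\mathbf{j}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Leb}{{\mathcal{L}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Conformal dimension of self-affine sets and graphs]{Conformal dimension of typical self-affine sets and of fractional Brownian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

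\begin{abstract}
We give a lower bound for the conformal Hausdorff dimension of a set made of thin pieces whose projections have H\"older densities, and we apply it to three models. First, a randomly perturbed self-affine set with strongly irreducible and proximal linear parts is almost surely minimal for conformal dimension if its affinity dimension exceeds $1$. Secondly, almost every self-affine sponge with distinct contraction directions and affinity dimension larger than $2$ is minimal. Thirdly, the graph of fractional Brownian motion is almost surely minimal for every Hurst index $H$; the case $H=1/2$ is a theorem of Binder, Hakobyan and Li.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Fix $d\ge2$ and invertible $d\times d$ matrices $A_1,\dots,A_N$ of norm less than $1$. Put $\Sigma=\{1,\dots,N\}^{\N}$, and $A_w=A_{w_1}\cdots A_{w_n}$ for a word $w=w_1\dots w_n$. For $a=(a_1,\dots,a_N)\in\R^{dN}$, the attractor of the maps $S_i(x)=A_ix+a_i$ is the \emph{self-affine set}
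$$
E_a=\Pi_a(\Sigma),\qquad \Pi_a(\bi)=\sum_{n\ge1}A_{\bi|n-1}\,a_{i_n}.
$$
It is called a \emph{sponge} when the matrices are diagonal. Let $Z_w$, indexed by the non-empty words, be independent random vectors with a common density which is bounded and compactly supported. The random set
\begin{equation}\label{eq:JPS}
E=\Pi(\Sigma),\qquad \Pi(\bi)=\sum_{n\ge1}A_{\bi|n-1}\,(a_{i_n}+Z_{\bi|n}),
\end{equation}
is called an \emph{almost self-affine set}, see Jordan, Pollicott and Simon \cite{JPS} and Falconer \cite{F10}.

Let $\alpha_1(A)\ge\dots\ge\alpha_d(A)$ be the singular values of $A$. Put $\varphi^t=\alpha_1\cdots\alpha_j\alpha_{j+1}^{t-j}$ for $j\le t\le j+1\le d$, and $\varphi^t=|\det|^{t/d}$ for $t>d$. The \emph{affinity dimension} is $s=\inf\{t:\sum_w\varphi^t(A_w)<\infty\}$. The Hausdorff dimensions of $E_a$ and $E$ never exceed $\min\{s,d\}$. Equality holds almost surely for $E$ \cite{JPS}, and for almost every $a$ if all $\|A_i\|<1/2$ \cite{F88,Sol}.

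A metric $D$ on $X\subset\R^d$ is \emph{quasisymmetric} to the Euclidean metric if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
$$
|x-y|\le t|x-z|\quad\Longrightarrow\quad D(x,y)\le\eta(t)D(x,z)\qquad(x,y,z\in X).
$$

\begin{defn}[Conformal dimension, \cite{Pan,MT}]
The \emph{conformal dimension} $\Cdim X$ is the infimum of $\dim_H(X,D)$ over all such metrics. The set $X$ is \emph{minimal} if $\Cdim X=\dim_HX$.
\end{defn}

Which self-affine sets are minimal? For the Assouad version of conformal dimension there are results of Mackay \cite{Mac}, K\"aenm\"aki, Ojala and Rossi \cite{KOR}, and B\'ar\'any, K\"aenm\"aki and Rossi \cite{BKR}. They rest on weak tangents, which give no lower bound for the Hausdorff version. For the latter, Binder, Hakobyan and Li \cite{BHL} proved that a Bedford-McMullen carpet with the same number of rectangles in every row is minimal; see also the survey \cite{Tys}. Whether a given random fractal is almost surely minimal is asked in \cite{RS,BHL}. The answer is negative for fractal percolation \cite{RS} and the Brownian sphere \cite{MiT}, and positive for the Brownian graph \cite{BHL} and fat fractal percolation \cite{AEP}.

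Our first result answers these questions for almost self-affine sets. The matrices are \emph{strongly irreducible} if they preserve no finite union of non-zero proper subspaces, and \emph{proximal} if some $A_w$ has a simple eigenvalue larger in modulus than all the others.

\begin{thm}\label{thm:almost}
Let $A_1,\dots,A_N$ be strongly irreducible and proximal, and let $E$ be given by \eqref{eq:JPS}. If $s>1$, then almost surely
$$
\Cdim E=\dim_HE=\min\{s,d\}.
$$
\end{thm}

The threshold is sharp, since Kovalev \cite{Kov} proved that $\dim_HX<1$ implies $\Cdim X=0$. Notice that $E$ is a Cantor set when $\{S_i\}$ is strongly separated and the perturbations are small. Strongly separated self-similar sets, in contrast, have conformal dimension $0$. A version of Theorem \ref{thm:almost} for arbitrary matrices is given in Theorem \ref{thm:ergodic}.

For sponges the perturbations can be dispensed with. An ergodic shift-invariant probability measure $m$ on $\Sigma$ has an entropy $h$ and exponents $0<\chi_1\le\dots\le\chi_d$, where $\alpha_j(A_{\bi|n})=e^{-\chi_jn+o(n)}$ for $m$-almost every $\bi$. Its \emph{Lyapunov dimension} $\dim_Lm$ is the number $t$ for which $\varphi^t(A_{\bi|n})=e^{-hn+o(n)}$ almost everywhere.

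\begin{thm}\label{thm:sponge}
Let $A_1,\dots,A_N$ be diagonal, of norm less than $1/2$. If $m$ is a Bernoulli measure with $\chi_1<\chi_2$ and $h>2\chi_1$, then $\Cdim E_a\ge\min\{\dim_Lm,d\}$ for almost every $a$. In particular, $E_a$ is minimal for almost every $a$ in the following cases:

\emph{(i)} $s>2$, and the vectors $(|(A_i)_{jj}|)_{i=1}^N$, $1\le j\le d$, are distinct;

\emph{(ii)} every $A_i$ equals $\diag(n_1,\dots,n_d)^{-1}$, where $2<n_1<n_2\le\dots\le n_d$ and $N>n_1^2$.
\end{thm}

\emph{Fractional Brownian motion} $B:\R^M\to\R^k$ of index $H\in(0,1)$ is the continuous centered Gaussian field with $B(0)=0$ whose coordinates are independent and satisfy $\EE(B_j(u)-B_j(v))^2=|u-v|^{2H}$.

\begin{thm}\label{thm:fbm}
If $M>Hk$, then the graph of $B$ over $[0,1]^M$ is almost surely minimal, of conformal dimension $M+(1-H)k$. In particular, the graph of a real fractional Brownian motion on $[0,1]$ has conformal dimension $2-H$ for every $H\in(0,1)$.
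\end{thm}

The case $M=k=1$, $H=1/2$ is the main theorem of \cite{BHL}, where the construction is tailored to Brownian paths. Since conformal dimension is a quasisymmetric invariant, we deduce

\begin{coro}
\emph{(i)} Graphs of real fractional Brownian motions with different indices are almost surely not quasisymmetrically equivalent.

\emph{(ii)} The same is true of two sets as in Theorem \ref{thm:almost} with different affinity dimensions in $(1,d]$.
\end{coro}

The starting point of the proofs is an idea of Zhang and Huang \cite[Section 5]{ZH}. They lift a $\delta$-chain from a projection of a Sierpi\'nski sponge into a single cylinder. As the cylinder is much thinner than it is long, the lifted chain is still long compared with its steps, even if the sponge is totally disconnected. We repeat this lifting along a sequence of scales and choose the cylinder at random each time, with probability proportional to the density of its projection. The result is a random set of conformal dimension at least $1$ whose law is dominated by the natural measure. The use of a rich family of such sets to bound conformal dimension is due to Hakobyan \cite{Hak}, and goes back to \cite{Pan,BT} for families of curves.

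\begin{remark}
We do not decide the case $s=1$ of Theorem \ref{thm:almost}, nor the case $M\le Hk$ of Theorem \ref{thm:fbm}. We also do not know whether $h>\chi_1$ suffices in Theorem \ref{thm:sponge}.
\end{remark}

Section 2 contains the general lower bound. Sections 3, 4 and 5 deduce Theorems \ref{thm:almost}, \ref{thm:sponge} and \ref{thm:fbm} from it.

\section{\textbf{Pillar systems and flat lifts}}

Write $\pi_k(x_1,\dots,x_d)=(x_1,\dots,x_k)$, and let $\Leb$ be Lebesgue measure. Dyadic cubes are half-open and have side length $\ell(Q)\le1$. We call $P\subset\R^d$ an \emph{$(L,r)$-pillar over $\R^k$} if
$$
|x-x'|\le L|\pi_k(x)-\pi_k(x')|+r\quad\text{for all }x,x'\in P.
$$

\begin{defn}[Pillar system]\label{def:pillar}
Consider a rooted tree with finite levels $W_n$, $n\ge0$. Suppose that each vertex $w$ carries a compact set $P_w\subset\R^d$ and a finite measure $\mu_w$ on $P_w$, that $P_v\subset P_w$ for each child $v$ of $w$, and that $\mu_w$ is the sum of the measures of the children of $w$. We call this a \emph{pillar system} if there are constants $1\le k\le d$, $0<\chi<\chi'$, $h>0$, $\beta>0$ and $L\ge1$ with the following property. Put $\kappa=h-k\chi$. For every $\eps>0$, all large $n$ and all $w\in W_n$,

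(P1) $P_w$ is an $(L,e^{-(\chi'-\eps)n})$-pillar over $\R^k$, and $\diam\pi_k(P_w)\le e^{-(\chi-\eps)n}$;

(P2) $\mu_w(P_w)\ge e^{-(h+\eps)n}$;

(P3) the image of $\mu_w$ under $\pi_k$ has a density $f_w$ such that, for all $y,y'\in\R^k$,
$$
f_w(y)\le e^{-(\kappa-\eps)n},\qquad |f_w(y)-f_w(y')|\le e^{-(\kappa-\eps)n}\big(e^{\chi n}|y-y'|\big)^\beta.
$$
\end{defn}

In this section $X$ and $\mu$ denote the set and the measure at the root of a pillar system.

\begin{thm}\label{thm:crit}
Let $t>1$ and $q=t/(t-1)$. If
\begin{equation}\label{eq:energy}
\sum_{Q\ \mathrm{dyadic}}\Big(\frac{\mu(Q)}{\ell(Q)}\Big)^q<\infty,
\end{equation}
then $\Cdim X\ge t$.
\end{thm}

\begin{remark}\label{rem:energy}
It follows that $\Cdim X\ge u$ under either of the following conditions:

(a) $u>1$ and $\mu(Q)\le C\ell(Q)^u$ for all dyadic $Q$;

(b) $u>2$ and $\sum_{\ell(Q)=r}\mu(Q)^2\le Cr^u$ for all dyadic $r$.

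\noindent Indeed, take $1<t<u$ in case (a) and $2\le t<u$ in case (b). Then $\sum_{\ell(Q)=r}\mu(Q)^q\le C'r^{u(q-1)}$; in case (b) this is Jensen's inequality, as $q\le2$. Since $u(q-1)>t(q-1)=q$, \eqref{eq:energy} holds.
\end{remark}

Let $J\subset\R$ be a dyadic interval, and let $\omega$ be a non-decreasing function with $\omega(r)\to0$ as $r\to0$. We call $g:J\to X$ a \emph{flat lift} if $\pi_1(g(y))=y$ for all $y\in J$, and
\begin{equation}\label{eq:flat}
|g(y)-g(y')|\le L|y-y'|+\omega(\ell(I))\,\ell(I)
\end{equation}
whenever $y,y'$ lie in a dyadic interval $I\subset J$. A flat lift may jump at every dyadic point.

\begin{lem}\label{lem:lift}
There are non-random $J$, $\omega$, $C$ and a random flat lift $g:J\to X$ such that
$$
\EE\,\Leb(g^{-1}(F))\le C\mu(F)\quad\text{for every compact }F\subset\R^d.
$$
\end{lem}

\begin{proof}
Choose $\chi_*>\chi$ and $\gamma\in(0,1)$ with $(1+\gamma)\chi_*<\chi'$, and put $\sigma=\beta(\chi_*-\chi)/2$. Choose $\eps\in(0,\chi)$ such that
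$$
(1+\gamma)\chi_*<\chi'-\eps,\qquad (2k+5)\eps\le\gamma\sigma.
$$
Let $n_0$ be large and $n_{j+1}=\lceil(1+\gamma)n_j\rceil\le2n_j$. Let $\ell_j$ be the largest power of $2$ with $\sqrt k\,\ell_j\le e^{-\chi_*n_j}$, and put
$$
r_j=e^{-(\chi'-\eps)n_j},\qquad \tau_j=e^{-(\kappa+\sigma)n_j},\qquad \delta_j=e^{-\eps n_j}.
$$
Then $\ell_j$ is strictly decreasing and $r_j/\ell_{j+1}\to0$.

A \emph{$j$-th pair} $(w,Y)$ consists of $w\in W_{n_j}$ and a dyadic cube $Y\subset\R^k$ of side $\ell_j$. By (P3) and $2\eps\le\sigma$,
\begin{equation}\label{eq:osc}
\sup_Yf_w-\inf_Yf_w\le e^{-(\kappa-\eps+2\sigma)n_j}\le\delta_j\tau_j.
\end{equation}
We call the pair \emph{heavy} if $\inf_Yf_w\ge\tau_j$; in this case $Y\subset\pi_k(P_w)$. For any $w_0\in W_{n_0}$, (P1) and (P2) give $\max f_{w_0}\ge e^{-(\kappa+(k+1)\eps)n_0}\ge2\tau_0$. So there is a heavy $0$-th pair $(w_0,Y_0)$.

Let $(w,Y)$ be a heavy $j$-th pair, let $Y'\subset Y$ be dyadic of side $\ell_{j+1}$, and let $y\in Y'$. Let $v$ run over the descendants of $w$ in $W_{n_{j+1}}$. By continuity, $\sum_vf_v=f_w$ everywhere. We claim that
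\begin{equation}\label{eq:light}
\sum_{v:\ (v,Y')\text{ is not heavy}}f_v(y)\le\delta_jf_w(y).
\end{equation}
Write $n=n_j$ and $n'=n_{j+1}$. If $f_v(y)>0$, then $\pi_k(P_v)$ lies in the cube with center $y$ and side $2e^{-(\chi-\eps)n'}$. The integral of $f_w$ over this cube is at most $2^ke^{-k(\chi-\eps)n'-(\kappa-\eps)n}$. By (P2), the number of such $v$ is therefore at most
$$
2^k\exp\big(\kappa(n'-n)+(k+1)\eps n'+\eps n\big).
$$
Each term on the left of \eqref{eq:light} is at most $2\tau_{j+1}$, by \eqref{eq:osc}. Hence the sum is at most
$$
2^{k+1}\tau_j\exp\big(-\sigma(n'-n)+(2k+3)\eps n\big)\le2^{k+1}e^{-2\eps n}\tau_j\le\delta_j\tau_j,
$$
and the claim follows.

Now we assign a random vertex $w(Y)$ to each dyadic $Y\subset Y_0$ of side $\ell_j$, $j\ge0$, so that $(w(Y),Y)$ is heavy. Put $w(Y_0)=w_0$. Given $w(Y)=w$ and $Y'\subset Y$ of side $\ell_{j+1}$, choose $w(Y')$ among the descendants $v$ of $w$ for which $(v,Y')$ is heavy, with probability proportional to $\inf_{Y'}f_v$. For every $y\in Y'$, \eqref{eq:osc} and \eqref{eq:light} show that the normalizing sum is at least $(1-\delta_j)^2f_w(y)>0$. So $v$ is chosen with probability at most $(1-\delta_j)^{-2}f_v(y)/f_w(y)$. Let $Y_j(y)$ be the dyadic cube of side $\ell_j$ containing $y$. Multiplying these bounds, we obtain
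\begin{equation}\label{eq:onepoint}
\PP\big(w(Y_j(y))=v\big)\le C_0f_v(y),\qquad C_0=\tau_0^{-1}\prod_{i\ge0}(1-\delta_i)^{-2},
\end{equation}
for all $y\in Y_0$ and $v\in W_{n_j}$.

The compact sets $P_{w(Y_j(y))}$ decrease, and their diameters tend to $0$ by (P1). Let $G(y)$ be their common point. Then $\pi_k(G(y))=y$, and $G(Y)$ is an $(L,r_j)$-pillar for every dyadic $Y\subset Y_0$ of side $\ell_j$. For compact $F$, \eqref{eq:onepoint} gives
$$
\EE\,\Leb(G^{-1}(F))\le C_0\sum_{v\in W_{n_j}:\ P_v\cap F\ne\emptyset}\mu_v(P_v).
$$
Letting $j\to\infty$, we get $\EE\,\Leb(G^{-1}(F))\le C_0\mu(F)$.

Finally, write $Y_0=J\times J'$ with $J\subset\R$. Let $z$ be uniformly distributed in $J'$ and independent of $G$, and put $g(y)=G(y,z)$; if $k=1$, put $g=G$. The required bound follows from Fubini's theorem. If $\ell_{j+1}<\ell(I)\le\ell_j$, then $g(I)$ is an $(L,r_j)$-pillar. So \eqref{eq:flat} holds with $\omega(r)=\sup\{r_j/\ell_{j+1}:\ell_{j+1}<r\}$.
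\end{proof}

The next lemma is a uniform version, for flat lifts, of the minimality of Cantor sets with small relative gaps \cite{Hak,BHL}. Fix $J$ and $\omega$ as above.

\begin{lem}\label{lem:qs}
Let $D$ be a quasisymmetric metric on $X$ and let $0<\alpha<1$. There are an integer $b\ge1$, a dyadic interval $I_0\subset J$ with $\omega(\ell(I_0))\le2^{-b}$, and $c>0$ with the following property. Let $\mathcal T$ be the family of dyadic subintervals of $I_0$ of lengths $2^{-bj}\ell(I_0)$, $j\ge0$. If $g$ is a flat lift and a finite family $\mathcal I\subset\mathcal T$ covers $I_0$, then
$$
\sum_{I\in\mathcal I}\big(\diam_Dg(I)\big)^\alpha\ge c.
$$
\end{lem}

\begin{proof}
Put $C_1=1+\eta(2L+2)$. Choose $b$ so large that $\theta=\eta(4(L+1)2^{-b})$ satisfies $C_1\theta^{1-\alpha}\le1$, and then choose $I_0$ with $\omega(\ell(I_0))\le2^{-b}$. Write $\Delta(I)=\diam_Dg(I)$.

Let $I\in\mathcal T$, and let $I_1,\dots,I_{2^b}$ be its consecutive subintervals of length $\delta=2^{-b}\ell(I)$. Let $x_i$ be the image of the left endpoint of $I_i$. By \eqref{eq:flat}, $|x_i-x_{i+1}|\le(L+1)\delta$, while $g(I_i)$ contains a point at distance at least $\delta/2$ from $x_i$. Thus $D(x_i,x_{i+1})\le\eta(2L+2)\Delta(I_i)$, and the triangle inequality gives
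$$
\Delta(I)\le C_1\sum_i\Delta(I_i).
$$
Moreover, $\diam g(I_i)\le(L+1)\delta$, and each point of $g(I_i)$ is at distance at least $\ell(I)/4$ from some point of $g(I)$. Thus $\Delta(I_i)\le\theta\Delta(I)$. It follows that
$$
\sum_i\Delta(I_i)^\alpha\ge(\theta\Delta(I))^{\alpha-1}\sum_i\Delta(I_i)\ge\Delta(I)^\alpha.
$$
By induction, $\sum_{I\in\mathcal I}\Delta(I)^\alpha\ge\Delta(I_0)^\alpha$. The number $\Delta(I_0)$ is at least the minimum of $D(x,x')$ over $x,x'\in X$ with $|x-x'|\ge\ell(I_0)/2$. This minimum is positive and does not depend on $g$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:crit}}]
Suppose that $\dim_H(X,D)<\alpha t$ for a quasisymmetric metric $D$ and some $\alpha<1$. Take $b,I_0,\mathcal T,c$ from Lemma \ref{lem:qs}. Let $X'$ be the closure of the union of the ranges of all flat lifts. By \eqref{eq:flat}, $X'$ has no isolated point.

Given a small $\eps>0$, cover $X'$ by finitely many non-empty relatively open sets $U_i$ with $\sum_i(\diam_DU_i)^{\alpha t}<\eps$. Then $0<\diam U_i<\ell(I_0)$. Let $l_i$ be the length occurring in $\mathcal T$ with $\diam U_i<l_i\le2^b\diam U_i$. For a dyadic cube $Q\subset\R^d$ put
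$$
\rho(Q)=\max\{\diam_DU_i:\ l_i=\ell(Q),\ U_i\cap Q\ne\emptyset\},
$$
where $\max\emptyset=0$. Then $\sum_Q\rho(Q)^{\alpha t}\le2^d\eps$. Let $Q^*$ be the closed $(L+1)\ell(Q)$-neighborhood of $Q$.

Let $g$ be a flat lift and $y\in I_0$. Choose $i$ with $g(y)\in U_i$, and let $Q$ be the dyadic cube of side $l_i$ containing $g(y)$. Then $I=\pi_1(Q)$ belongs to $\mathcal T$ and contains $y$. Since $\diam g(I)\le(L+1)l_i$, we have $g(I)\subset Q^*$, and so $\Leb(g^{-1}(Q^*))\ge\ell(Q)$. Since $U_i$ contains a point at distance at least $2^{-b}l_i/3$ from $g(y)$, we also have
$$
\diam_Dg(I)\le2\eta\big(3(L+1)2^b\big)\rho(Q).
$$
The finitely many intervals obtained in this way cover $I_0$. By Lemma \ref{lem:qs},
$$
c\le C\sum_Q\rho(Q)^\alpha\,\frac{\Leb(g^{-1}(Q^*))}{\ell(Q)},
$$
where $C$ does not depend on $g$ or $\eps$. Apply this to the random lift of Lemma \ref{lem:lift} and take expectations. H\"older's inequality gives
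$$
c\le C'(2^d\eps)^{1/t}\Big(\sum_Q\Big(\frac{\mu(Q^*)}{\ell(Q)}\Big)^q\Big)^{1/q}.
$$
The last sum is at most a constant multiple of the sum in \eqref{eq:energy}. Letting $\eps\to0$ yields a contradiction.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:almost}}}

Throughout this section $E$ is the set \eqref{eq:JPS}. We first prove a statement with no algebraic assumption on the matrices.

\begin{thm}\label{thm:ergodic}
Let $m$ be an ergodic measure on $\Sigma$, and let $k$ be the multiplicity of its smallest exponent $\chi_1$. If $\dim_Lm>k$, then $\Cdim E\ge\min\{\dim_Lm,d\}$ almost surely.
\end{thm}

Put $\chi=\chi_1$ and $\chi'=\chi_{k+1}$; if $k=d$, take any $\chi'>\chi$. The assumption means that $h>k\chi$. We write $[w]$ for the cylinder of $w$, and $\bi\wedge\bj$ for the longest common prefix of $\bi$ and $\bj$.

Apply Oseledets' theorem to $A_{\bi|n}^T=A_{i_n}^T\cdots A_{i_1}^T$. For almost every $\bi$, the span of the $d-k$ most contracted singular directions of $A_{\bi|n}^T$ converges to a subspace $V(\bi)$, on which $A_{\bi|n}^T$ has norm at most $e^{-\chi'n+o(n)}$. On any complement of $V(\bi)$, the least expansion of $A_{\bi|n}^T$ is then $e^{-\chi n+o(n)}$. After permuting the coordinates, we may assume that $\R^k=\R^k\times\{0\}$ is a complement of $V(\bi)$ on a set of positive measure.

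By the theorems of Shannon-McMillan-Breiman and Egorov, there are $L\ge1$ and a compact set $K\subset\Sigma$ with $m(K)>0$ such that, uniformly for $\bi\in K$,
\begin{gather}
m[\bi|n]=e^{-hn+o(n)},\qquad \alpha_j(A_{\bi|n})=e^{-\chi_jn+o(n)},\label{eq:unif1}\\
|A_{\bi|n}^T\xi|\ge e^{-\chi n-o(n)}|\xi|\ \ (\xi\in\R^k),\qquad
|A_{\bi|n}^Tv|\le e^{-\chi'n+o(n)}|v|\ \ (v\in V(\bi)),\label{eq:unif2}
\end{gather}
and every unit vector is $\xi+v$ with $\xi\in\R^k$, $v\in V(\bi)$ and $|\xi|,|v|\le L$.

We may also assume that, for some $c_0>0$,
\begin{equation}\label{eq:mass}
m(K\cap[w])\ge c_0|w|^{-2}m[w]\quad\text{whenever }K\cap[w]\ne\emptyset,\ |w|\ge1.
\end{equation}
To arrange this, run through a list containing every non-empty word infinitely often, and delete $[w]$ from the current set whenever the inequality fails. The total measure deleted is at most $c_0\sum_nn^{-2}$, which is less than $m(K)$ for small $c_0$. The remaining compact set satisfies \eqref{eq:mass}.

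Let $W_n$ be the set of words $w$ of length $n$ with $K\cap[w]\ne\emptyset$. Let $P_w=\Pi(K\cap[w])$, and let $\mu_w$ be the image of $m|_{K\cap[w]}$ under $\Pi$. Property (P2) follows from \eqref{eq:unif1} and \eqref{eq:mass}. If $x,x'\in P_w$, then $x-x'=A_wz$ with $|z|\le C$. Fix $\bi\in K\cap[w]$. For a unit vector $\xi+v$ as above,
$$
\langle\xi+v,x-x'\rangle\le L|\pi_k(x)-\pi_k(x')|+C|A_w^Tv|.
$$
Together with \eqref{eq:unif1} and \eqref{eq:unif2}, this gives (P1).

To prove (P3) we adapt the Fourier method for local times (see \cite{Pitt}) to the tree. Related regularity results for randomly perturbed self-similar sets on the line are in \cite{DSSS,BR}. Given $w\in W_n$ and distinct $\bi_1,\dots,\bi_p\in K\cap[w]$, $p\ge2$, put
$$
l_1=n,\qquad l_j=\max_{i<j}|\bi_i\wedge\bi_j|\quad(j\ge2),\qquad l_j^*=\max_{i\ne j}|\bi_i\wedge\bi_j|\ge l_j.
$$
We record two facts. Consider a word at which the sequences split into $b\ge2$ groups. It equals $\bi_j|l_j$ for exactly $b-1$ indices $j\ge2$, and it equals $\bi_j|l_j^*$ for at most $b$ indices $j$. Since $b\le2(b-1)$,
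\begin{equation}\label{eq:tree}
\sum_j(l_j^*-n)\le2\sum_j(l_j-n).
\end{equation}
Next, for $j\ge2$ and given $\bi_1,\dots,\bi_{j-1}$, the condition $l_j=l$ confines $\bi_j$ to at most $p$ cylinders of length $l$. Integrating in $\bi_p,\dots,\bi_1$ in turn and using \eqref{eq:unif1}, we obtain
\begin{equation}\label{eq:integrate}
\int_{(K\cap[w])^p}\prod_je^{\lambda(l_j-n)}\,dm^p\le Ce^{-(h-\eps)np}\qquad(0\le\lambda<h-\eps).
\end{equation}
Here and below, $C$ may depend on $p$, $\eps$ and $\lambda$, but not on $w$. Tuples with repetitions are negligible because $m|_K$ has no atom.

\begin{lem}\label{lem:density}
There is $\beta>0$ such that \emph{(P3)} holds almost surely.
\end{lem}

\begin{proof}
Let $\psi$ be the characteristic function of $Z_w$. We have $\theta=\sup_{|\zeta|\ge1}|\psi(\zeta)|<1$. The marginals of $Z_w$ have uniformly bounded densities, so the restrictions of $\psi$ to $k$-dimensional subspaces are uniformly bounded in $L^2$. Fix $\beta>0$ with
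$$
2\beta\le\min\Big\{1,\frac{\log(1/\theta)}{\chi+1}\Big\},\qquad(k+4\beta)\chi<h.
$$
Let $\eps\in(0,\beta)$ be so small that $\chi_+=\chi+\eps$ satisfies $(k+4\beta)\chi_+<h-\eps$, and let $p$ be a large even integer.

For $\xi_1,\dots,\xi_p\in\R^k$, independence gives
$$
\Psi(\xi):=\Big|\EE\exp\Big(\mathrm i\sum_j\langle\xi_j,\Pi(\bi_j)\rangle\Big)\Big|=\prod_u|\psi(A_{u^-}^T\zeta_u)|,\qquad \zeta_u=\sum_{j:\ \bi_j\in[u]}\xi_j,
$$
where $u^-$ is the word $u$ without its last letter. We keep three groups of factors, given by
$$
u=\bi_j|(l_j+1),\qquad u=\bi_j|(l_j+2),\qquad u=\bi_j|l\ \ (l\ge l_j^*+3),
$$
for $1\le j\le p$. In each case $j$ is the least index with $\bi_j\in[u]$, so all these words are distinct.

In each of the first two groups, the map $(\xi_j)\mapsto(\zeta_u)$ is triangular with determinant $1$. By the Cauchy-Schwarz inequality and \eqref{eq:unif2}, the product of these two groups has integral at most $C\prod_je^{k\chi_+l_j}$ over $\R^{kp}$.

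In the third group $\zeta_u=\xi_j$. By \eqref{eq:unif2}, at least $\chi_+^{-1}\log|\xi_j|-l_j^*-C$ of the factors with index $j$ are at most $\theta$. So their product is at most $C(e^{-\chi_+l_j^*}|\xi_j|)^{-2\beta}$. Combining these bounds with \eqref{eq:tree}, we get
\begin{equation}\label{eq:fourier}
\int\Psi(\xi)\prod_j|\xi_j|^{2\beta}\,d\xi\le Ce^{(k+2\beta)\chi_+np}\prod_je^{(k+4\beta)\chi_+(l_j-n)}.
\end{equation}

Let $f$ be the convolution of the projection of $\mu_w$ with a smooth probability density supported in the unit ball. Expand $(f(y)-f(y'))^p$ by Fourier inversion, and use $|e^{-\mathrm i\langle\xi,y\rangle}-e^{-\mathrm i\langle\xi,y'\rangle}|\le2|\xi|^{2\beta}|y-y'|^{2\beta}$. By \eqref{eq:fourier} and \eqref{eq:integrate},
$$
\EE|f(y)-f(y')|^p\le CR_n^p\,|y-y'|^{2\beta p},\qquad R_n=e^{((k+2\beta)\chi_+-h+\eps)n},
$$
uniformly in the mollifier. All these functions are supported in a fixed ball. If $p>k/\eps$, Kolmogorov's continuity theorem bounds the $p$-th moment of the $(2\beta-\eps)$-H\"older seminorm of $f$ by $CR_n^p$. By Fatou's lemma and the Arzel\`a-Ascoli theorem, the projection of $\mu_w$ has a continuous density $f_w$ obeying the same bound.

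Take $p$ so large that $e^{\eps p}>N$. By the Borel-Cantelli lemma, almost surely the seminorm of $f_w$ is at most $e^{\eps n}R_n$ for all large $n$ and all $w\in W_n$. That is,
$$
|f_w(y)-f_w(y')|\le e^{-(\kappa-O(\eps))n}\big(e^{\chi n}|y-y'|\big)^{2\beta-\eps}.
$$
The support of $f_w$ has diameter at most $e^{-(\chi-\eps)n}$, so $f_w\le e^{-(\kappa-O(\eps))n}$. The second inequality of (P3), with $O(\eps)$ in place of $\eps$, follows from the display if $|y-y'|\le e^{-\chi n}$, and from the bound on $f_w$ otherwise. Since $\eps$ is arbitrarily small, (P3) holds.
\end{proof}

The following estimate is of the type used by Falconer \cite{F10}.

\begin{lem}\label{lem:frostman}
Let $\mu$ be the measure at the root and let $0<u<\min\{\dim_Lm,d\}$. Almost surely, $\sup_Q\mu(Q)/\ell(Q)^u<\infty$.
\end{lem}

\begin{proof}
Take $u<t<\min\{\dim_Lm,d\}$. For an invertible matrix $A$ and a cube $Q$ of side $r$,
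$$
\PP(AZ_w\in Q)\le C\prod_j\min\{1,r/\alpha_j(A)\}\le Cr^t/\varphi^t(A).
$$
Use the numbers $l_j$ with $n=0$. The variable $Z_{\bi_j|(l_j+1)}$ enters $\Pi(\bi_j)$ with coefficient $A_{\bi_j|l_j}$, and does not enter $\Pi(\bi_i)$ for $i<j$. By successive conditioning,
$$
\PP\big(\Pi(\bi_1),\dots,\Pi(\bi_p)\in Q\big)\le C\prod_j\frac{r^t}{\varphi^t(A_{\bi_j|l_j})}.
$$
Since $t<\dim_Lm$, there is $\lambda<h$ with $1/\varphi^t(A_{\bi|l})\le Ce^{\lambda l}$ on $K$. Hence \eqref{eq:integrate} gives $\EE\,\mu(Q)^p\le Cr^{tp}$. Only $O(r^{-d})$ dyadic cubes of side $r$ can meet $E$. Choose $p$ with $p(t-u)>d$ and apply the Borel-Cantelli lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:ergodic}}]
By Lemma \ref{lem:density}, the sets $P_w\subset E$ and the measures $\mu_w$ almost surely form a pillar system. Apply Lemma \ref{lem:frostman} and Remark \ref{rem:energy}(a).
\end{proof}

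To choose $m$ we use two known results. The planar case of the second one is due to Morris and Shmerkin \cite{MSh}.

\begin{prop}\label{prop:known}
Let $A_1,\dots,A_N$ be strongly irreducible and proximal.

\emph{(i) (Guivarc'h and Raugi \cite{GR})} Every fully supported Bernoulli measure has $\chi_1<\chi_2$.

\emph{(ii) (Morris and Sert \cite{MSe})} If $0<s<d$ and $\eps>0$, there are $n\ge1$ and $\Gamma\subset\{1,\dots,N\}^n$ such that $\{A_w\}_{w\in\Gamma}$ is strongly irreducible and proximal, and some fully supported Bernoulli measure on $\Gamma^{\N}$ has Lyapunov dimension at least $s-\eps$.
\end{prop}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:almost}}]
If $s\ge d$, let $m$ be the Bernoulli measure with weights $|\det A_i|^{s/d}$. Then $\dim_Lm=s$.

If $1<s<d$, take $\eps<s-1$, and let $m$ be the average of the first $n$ shifts of the measure in Proposition \ref{prop:known}(ii). This is an ergodic measure on $\Sigma$. Its entropy and exponents are those of the Bernoulli measure divided by $n$, so $\dim_Lm\ge s-\eps>1$.

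In both cases $k=1$, by Proposition \ref{prop:known}(i). Theorem \ref{thm:ergodic} gives $\Cdim E\ge\min\{s,d\}$ almost surely, and $\Cdim E\le\dim_HE\le\min\{s,d\}$ always.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:sponge}}}

The entropy and the exponents of a Bernoulli measure are continuous in its weights, so we may assume that the weights of $m$ are rational. Let $W$ be the set of words of length $n_*$ whose letter frequencies equal these weights, where $n_*$ is a large multiple of their common denominator. After permuting the coordinates, all $A_w$ with $w\in W$ equal one matrix
$$
\Lambda=\diag(\lambda_1,\dots,\lambda_d),\qquad|\lambda_j|=e^{-\chi_jn_*}.
$$
Also $\#W=e^{hn_*-o(n_*)}$, so $\#W\cdot\lambda_1^2>1$. For $V\subset W^n$, let $\mu_V$ be the image under $\Pi_a$ of the uniform Bernoulli measure on $V^{\N}$.

We use the transversality of \cite{F88,Sol}. Let $\theta=\max_i\|A_i\|<1/2$. For $\bi\ne\bj$, the $j$-th coordinate $T_j(a)$ of $\Pi_a(\bi)-\Pi_a(\bj)$ is $(A_{\bi\wedge\bj})_{jj}$ times a linear form in the $j$-th coordinates of $a_1,\dots,a_N$. The coefficients of this form have $\ell^1$-norm at least $2-2\theta/(1-\theta)>0$. Let $\phi\ge0$ be smooth and compactly supported on $\R^{dN}$. If $\bi,\bj\in W^{\N}$ have exactly $l$ initial blocks in common, it follows that
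\begin{gather}
\Big|\int e^{\mathrm i\xi T_1(a)}\phi(a)\,da\Big|\le C(1+|\lambda_1^l\xi|)^{-3},\label{eq:trans1}\\
\int_{\{|T_j(a)|\le r_j\text{ for all }j\}}\phi(a)\,da\le C\prod_j\min\{1,r_j|\lambda_j|^{-l}\}.\label{eq:trans2}
\end{gather}
The next lemma follows the Fourier approach of Feng and Feng \cite{FF}.

\begin{lem}\label{lem:sub}
For almost every $a$ the following holds. If $n\ge1$, $V\subset W^n$ and $\#V\cdot\lambda_1^{2n}>1$, then the image of $\mu_V$ under $\pi_1$ has a H\"older density, and $\mu_V$ is the measure at the root of a pillar system contained in $E_a$.
\end{lem}

\begin{proof}
There are countably many sets $V$, so we may fix one. Let $\nu$ be the image of $\mu_V$ under $\pi_1$, and choose $t\in(2,3)$ with $\#V\cdot|\lambda_1|^{nt}>1$. By \eqref{eq:trans1},
$$
\int|\widehat\nu(\xi)|^2\phi(a)\,da\le C\sum_{l\ge0}(\#V)^{-l}|\lambda_1^{nl}\xi|^{-t}\le C'|\xi|^{-t}.
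$$
Let $0<\beta<t/2-1$. By the Cauchy-Schwarz inequality and Fubini's theorem, $\int(1+|\xi|)^\beta|\widehat\nu(\xi)|\,d\xi<\infty$ for almost every $a$. For such $a$, the measure $\nu$ has a bounded $\beta$-H\"older density.

For $w\in V^l$, let $P_w=S_w(\Pi_a(V^{\N}))$, and let $\mu_w$ be $(\#V)^{-l}$ times the image of $\mu_V$ under $S_w$. By scaling, (P1)--(P3) hold with $k=L=1$ and with $-n\log|\lambda_1|$, $-n\log|\lambda_2|$, $\log\#V$ as the constants $\chi$, $\chi'$, $h$ of Definition \ref{def:pillar}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sponge}}]
Put $t_0=\min\{\dim_Lm,d\}>1$.

\medskip
\textit{Case 1.} $t_0>2$.

Let $2<u<t<t_0$, and take $n_*$ so large that $\#W\cdot\varphi^t(\Lambda)>1$. By \eqref{eq:trans2},
$$
\int\sum_{\ell(Q)=r}\mu_W(Q)^2\,\phi(a)\,da\le C\sum_{l\ge0}\frac{r^t}{(\#W\cdot\varphi^t(\Lambda))^l}\le C'r^t.
$$
Multiplying by $r^{-u}$ and summing over dyadic $r$, we see that $\mu_W$ satisfies condition (b) of Remark \ref{rem:energy} for almost every $a$. By Lemma \ref{lem:sub}, $\Cdim E_a\ge u$.

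\medskip
\textit{Case 2.} $t_0\le2$.

If $\#W>|\lambda_1\lambda_2|^{-1}$, replace $W$ by a subset with $\lfloor|\lambda_1\lambda_2|^{-1}\rfloor$ elements. Since $\chi_1<\chi_2$, we still have $\#W\cdot\lambda_1^2>1$ for large $n_*$. Moreover,
\begin{equation}\label{eq:limit}
1+\frac{\log(\#W\cdot|\lambda_1|)}{-\log|\lambda_2|}\longrightarrow t_0\quad\text{as }n_*\to\infty.
\end{equation}
Choose $R\ge1$ such that all $S_i$ map $[-R,R]^d$ into itself for $a$ in the support of $\phi$. Let $F_w=\pi_2(S_w([-R,R]^d))$. By \eqref{eq:trans2}, the number of ordered pairs of distinct $w,w'\in W^n$ with $F_w\cap F_{w'}\ne\emptyset$ has $\phi$-integral at most
$$
C(\#W)^n\sum_{l<n}\big(\#W\cdot|\lambda_1\lambda_2|\big)^{n-l}\le Cn(\#W)^n.
$$
So for almost every $a$ with $\phi(a)>0$, this number is at most $n^3(\#W)^n$ for all large $n$. By Tur\'an's theorem, there is $V\subset W^n$ with $\#V\ge(\#W)^n/(n^3+1)$ whose rectangles $F_w$ are pairwise disjoint. Lemma \ref{lem:sub} applies to $V$ when $n$ is large.

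The rectangles $F_w$, $w\in V^l$, are disjoint translates of one another, with shorter side $2R|\lambda_2|^{nl}$. If $Q$ is a cube of side $|\lambda_2|^{nl}$, then $\pi_2(Q)$ meets a bounded number of them. Since the first projection of $\mu_V$ has a bounded density,
$$
\mu_V(Q)\le C(\#V)^{-l}|\lambda_2/\lambda_1|^{nl}.
$$
By Remark \ref{rem:energy}(a),
$$
\Cdim E_a\ge1+\frac{\log(\#V\cdot|\lambda_1|^n)}{-n\log|\lambda_2|}.
$$
Let $n\to\infty$ and use \eqref{eq:limit}. This proves the first assertion of the theorem.

\medskip
In case (ii), apply the first assertion to the uniform Bernoulli measure, whose Lyapunov dimension is $s$.

In case (i), there is an ergodic measure of Lyapunov dimension $s$, by K\"aenm\"aki \cite{Kae}. The Bernoulli measure with the same one-letter marginal has the same exponents and no smaller entropy. The exponent of each coordinate is a linear function of the weights, and these $d$ functions are distinct. So a small change of the weights gives a Bernoulli measure $m$ with $\chi_1<\chi_2$ and $\dim_Lm>\max\{2,s-\eps\}$. Then $h>\chi_1+\chi_2>2\chi_1$, and the first assertion applies.
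\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:fbm}}}

Here the pillars are the graphs over dyadic cubes, and the projected densities are local times. We need the following classical estimate.

\begin{prop}[\cite{Pitt,Xiao}]\label{prop:loc}
Let $M>Hk$. The image of $\Leb|_{[0,1]^M}$ under $B$ almost surely has a continuous density $f$. There is $\beta\in(0,1/2)$ such that, for every even $p$,
$$
\EE|f(y)-f(y')|^p\le C_p|y-y'|^{2\beta p}\qquad(y,y'\in\R^k).
$$
\end{prop}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:fbm}}]
Let $R=\diam B([0,1]^M)$, let $[f]_\beta$ be the $\beta$-H\"older seminorm of $f$, and put $T=R+[f]_\beta+\sup f$. We first check that $T$ has finite moments of all orders. By Proposition \ref{prop:loc} and Kolmogorov's continuity theorem, for large even $p$ the seminorm of $f$ on the ball of radius $r\ge1$ about $0$ has $p$-th moment at most $C_pr^{\beta p}$. The function $f$ vanishes outside the ball of radius $R$, and $R$ has Gaussian tails. Splitting according to the integer part of $R$ and using the Cauchy-Schwarz inequality, we see that $[f]_\beta$ has all moments. So has $\sup f\le R^\beta[f]_\beta$.

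Let $W_n$ be the set of closed dyadic subcubes of $[0,1]^M$ of side $2^{-n}$. For $w\in W_n$ put
$$
P_w=\{(B(u),u):u\in w\}\subset\R^{k+M},
$$
and let $\mu_w$ be the image of $\Leb|_w$ under $u\mapsto(B(u),u)$. Set
$$
\chi=H\log2,\qquad\chi'=\log2,\qquad h=M\log2.
$$
Then $P_w$ is a $(1,\sqrt M\,2^{-n})$-pillar over $\R^k$, and $\mu_w(P_w)=e^{-hn}$.

Let $u_w$ be the lowest corner of $w$. The field $u\mapsto2^{Hn}(B(u_w+2^{-n}u)-B(u_w))$ has the law of $B$. Let $f^{(w)}$ and $T_w$ be the corresponding copies of $f$ and $T$. Then
$$
\diam\pi_k(P_w)\le e^{-\chi n}T_w,\qquad f_w(y)=e^{-\kappa n}f^{(w)}\big(e^{\chi n}(y-B(u_w))\big).
$$
By the Borel-Cantelli lemma, almost surely $\max_{w\in W_n}T_w\le e^{\eps n}$ for every $\eps>0$ and all large $n$. Thus (P1)--(P3) hold.

Put $t_0=M+(1-H)k>1$. A cube $Q\subset\R^{k+M}$ of side $2^{-n}$ meets at most $3^M$ of the sets $P_w$, $w\in W_n$. Hence, for large $n$,
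$$
\mu(Q)\le3^M2^{-kn}e^{-(\kappa-\eps)n}=3^Me^{\eps n}\ell(Q)^{t_0}.
$$
By Remark \ref{rem:energy}(a), the graph has conformal dimension at least $t_0$.

Finally, each of the $2^{Mn}$ sets $P_w$ is covered by $O(2^{(1-H)kn}e^{k\eps n})$ cubes of side $2^{-n}$. So the Hausdorff dimension of the graph is at most $t_0$, and the graph is minimal.
\end{proof}

\end{document}
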